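\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\SSS}{\mathcal S}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\tV}{\widetilde V}
\newcommand{\tVV}{\widetilde{\mathcal V}}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\renewcommand{\mod}{\operatorname{mod}}

\begin{document}

\title[Typical dynamics along curves]{Unrectifiability of the Multibrot set\\
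and typical dynamics along curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the polynomials $z^d+c$ as $c$ runs along an arbitrary rectifiable curve. Off the symmetry axes of the Multibrot set, almost every parameter on the curve is hyperbolic, or has a neutral cycle, or is infinitely renormalizable. So the real slices are the only place where Jakobson's phenomenon occurs. We also show that a continuum in the Multibrot set has Hausdorff dimension greater than one as soon as it contains a non-renormalizable parameter, with all cycles repelling, off these axes. The proofs combine parapuzzle geometry with the dynamical Andr\'e--Oort theorem.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the typical dynamics in real one-parameter families of complex polynomials
$$
f_c:z\mapsto z^d+c,\qquad d\ge 2 .
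$$
Let $\MM$ be the Multibrot set, consisting of those $c$ for which the critical orbit $\xi_n(c)=f_c^n(0)$ is bounded. A parameter $c$ is called

\smallskip\noindent$\bullet$ {\it hyperbolic} if the critical orbit tends to an attracting cycle or to $\infty$;

\smallskip\noindent$\bullet$ {\it neutral} if $f_c$ has a cycle whose multiplier has modulus one;

\smallskip\noindent$\bullet$ a {\it Yoccoz parameter} if $c\in\MM$, all cycles are repelling, and $f_c$ is at most finitely renormalizable.

\smallskip
All remaining parameters are infinitely renormalizable. The set $\NN$ of Yoccoz parameters is where chaotic dynamics lives. It contains the {\it Collet--Eckmann} parameters, those $c\in\MM$ for which $|Df_c^n(c)|$ grows exponentially.

Two contrasting facts are known about its size. It has zero area: this is due to Shishikura \cite{S1} for $d=2$, and to Avila, Lyubich and Shen \cite{ALS} in general. But for even $d$ it meets the real line in a set of positive length \cite{J,BC}, almost every point of which is Collet--Eckmann \cite{L,AM,ALS}. Neither fact decides what happens along any other given curve. A dimension count does not decide it either, since already for $d=2$ the set $\NN$ has Hausdorff dimension two \cite{S2}.

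We show that the real line and its symmetric copies are the only exceptions. Let
$$
\Sigma=\{c\in\C:\ c^{d-1}\in\R\}
$$
be the union of the $d-1$ symmetry axes of $\MM$. For even $d$, these are the parameters for which $f_c$ is conjugate by a rotation to a map with real $c$.

\begin{thm}\label{main}
Let $\Gamma\subset\C$ be a rectifiable curve. Then $(\Gamma\cap\NN)\sm\Sigma$ has zero length, and so does $\Gamma\cap\NN$ if $d$ is odd. Consequently, almost every $c\in\Gamma$ is hyperbolic, or neutral, or infinitely renormalizable, or else $f_c$ is conjugate by a rotation to a real unimodal Collet--Eckmann map.
\end{thm}

In other words, $\NN\sm\Sigma$ is purely unrectifiable. This is a converse to Jakobson's theorem: a curve can carry a positive length of Collet--Eckmann parameters only where it runs along a symmetry axis.

\begin{cor}\label{lines}
On {\rm every} straight line not contained in $\Sigma$, almost every parameter is hyperbolic or infinitely renormalizable.
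\end{cor}

By Fubini's theorem, the corollary contains the zero area theorem quoted above.

Our second result concerns paths that stay inside $\MM$. The real vein of the Mandelbrot set is a segment, but this too is exceptional.

\begin{thm}\label{veins}
Let $X\subset\MM$ be a continuum with more than one point. If $X$ contains a non-renormalizable parameter of $\NN\sm\Sigma$, then $\dim_H X>1$.
\end{thm}

For example, no path of finite length joins $0$ to $i$ within the Mandelbrot set.

\begin{rem}
Theorem \ref{main} falls short of a full description, since it says nothing about the length of the set of infinitely renormalizable parameters on $\Gamma$. Nor does our method apply to maps with several critical points.
\end{rem}

Theorem \ref{main} has a probabilistic part and a rigidity part. Let us call $c$ {\it conical} if there are $n_k\ge1$ and $r_k\to0$ such that the functions
$$
\zeta\mapsto \xi_{n_k}(c+r_k\zeta)
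$$
converge on $\D$ to a non-constant holomorphic function. This is a weak form of Tan Lei's similarity \cite{T} between the parameter and dynamical planes. In \S\ref{diffuse} we define a class of {\it diffuse} measures, which includes the length on a Lipschitz graph.

\begin{thm}\label{conical}
With respect to any diffuse measure, almost every Yoccoz parameter is conical.
\end{thm}

If $c$ is conical and is a density point of $\MM$ along a curve, then the tangent line is carried to an analytic arc in the Julia set. The rigidity part says that this is almost impossible.

\begin{thm}\label{arcs}
For all but countably many $c\in\NN$ the following holds: if $J(f_c)$ contains an analytic arc, then $d$ is even and $c\in\Sigma$.
\end{thm}

\begin{rem}
Theorem \ref{conical} rests on the parapuzzle bounds of \cite{ALS}. Lemma \ref{growth} is the probabilistic argument of \cite[\S5]{ALS}, run for a more general measure. The two-step return used in Lemma \ref{climb} comes from the proof of \cite[Theorem 6.3]{ALS}. There it serves to find gaps of definite area in $\MM$. A curve may avoid such gaps, as the real line does, and this is why rigidity is needed.
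\end{rem}

\begin{rem}
The principle that smooth arcs force real multipliers goes back to Fatou; see \cite{EvS}. Hubbard and Schleicher \cite{HS} used the scarcity of analytic arcs in filled Julia sets to study paths in the multicorns. We pass from a real multiplier to a real parameter by means of a theorem of Ghioca, Krieger, Nguyen and Ye \cite{GKNY}. The dichotomy ``analytic, or of dimension greater than one'' behind Theorem \ref{veins} is familiar from Zdunik's work \cite{Z}, and the transfer of dimension to the parameter plane follows Shishikura \cite{S2}.
\end{rem}

\subsection{Notations}
$\D_r(x)$ is the open disk with center $x$ and radius $r$, and $\D=\D_1(0)$. For a round disk $D$, we write $2D$ for the concentric disk of twice the radius. {\it Length} is one-dimensional Hausdorff measure. An {\it analytic arc} has an analytic parametrization with non-vanishing derivative. A parameter is {\it pcf} if its critical orbit is finite. We abbreviate ``quasiconformal'' to ``qc'', and write $f$, $J$ for $f_c$, $J(f_c)$ when $c$ is fixed.

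\section{Puzzle and parapuzzle}

This section lists the known results that we use. Statements of \cite{ALS,AKLS} are numbered as in the arXiv versions.

\subsection{Topology}
A {\it dendrite} is a locally connected continuum containing no Jordan curve. The {\it branches} of a dendrite $J$ at $x$ are the components of $J\sm\{x\}$. Two arcs that leave $x$ into the same branch share an initial subarc, so branches correspond to germs of arcs. A locally injective path in a dendrite is injective.

For a non-renormalizable $c\in\NN$, let $\alpha$ be the dividing fixed point. We call $c$ {\it $\alpha$-Misiurewicz} if the critical orbit lands at $\alpha$.

\smallskip\noindent{\bf (T1)} For $c\in\NN$, the filled Julia set equals $J$ and is a dendrite. Every arc in $J$ contains a preperiodic point. If $f$ is non-renormalizable, every arc in $J$ contains an iterated preimage of $\alpha$. This expresses the shrinking of puzzle pieces \cite{KL}; see also \cite{Sc}.

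\smallskip\noindent{\bf (T2)} For $c\in\NN$, the branches of $J$ at $x$ are separated from each other by the external rays landing at $x$. A periodic point has finitely many branches. The $q$ branches at $\alpha$ are permuted cyclically, and $q$ is constant on each limb of $\MM$. A point with at least three branches is preperiodic or precritical \cite{Le,Ki}.

\smallskip\noindent{\bf (T3)} Let $c\in\NN$ be non-renormalizable or non-pcf. Then $c$ has arbitrarily small neighborhoods whose boundaries meet $\MM$ only at pcf parameters. If $c$ is non-renormalizable, these can be taken non-renormalizable and $\alpha$-Misiurewicz. This expresses the shrinking of parapuzzle pieces: see \cite{AKLS}, \cite[\S3 and Remark 6.1]{ALS} and \cite{Sc}.

\subsection{The principal nest}\label{nest}
The non-renormalizable Yoccoz parameters are covered by countably many Misiurewicz wakes. Fix one, and let $Z$ be the set of non-renormalizable Yoccoz parameters in it with recurrent critical point.

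Let $c\in Z$. To each puzzle piece $Y\ni0$ corresponds a parapuzzle piece $\YY$, the closure of the set of parameters with the same combinatorics up to the depth of $Y$. Parapuzzle pieces are closed Jordan disks, and any two are nested or have disjoint interiors. Those around $c$ contain it in their interiors and shrink to it.

A piece $Q\ni0$ is a {\it child} of a piece $V\ni0$ if some $f^t:Q\to V$, $t\ge1$, is a branched covering of degree $d$. The principal nest is $V^0\supset V^1\supset\dots$, where $V^{n+1}$ is the central domain of the first return map $g_n$ to $V^n$. Every other domain of $g_n$ is mapped univalently onto $V^n$. Let $s_n\ge0$ be minimal with $g_n^{s_n+1}(0)\in V^{n+1}$. Let $\tV^{n+2}\ni 0$ be the pullback of $V^n$ by $g_n^{s_n+1}$, so that $V^{n+2}\subset\tV^{n+2}\subset V^{n+1}$. Put
$$
m_n=\mod(V^n\sm V^{n+1}),\quad M_n=\mod(\VV^n\sm\VV^{n+1}),\quad \tM_n=\mod(\tVV^{n+2}\sm\VV^{n+2}).
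$$

\smallskip\noindent{\bf (P1)} There is $\delta>0$ such that every $c\in Z$ has infinitely many levels $n$ for which $M_n\ge\delta$, and $m_n\ge\delta$ throughout $Z\cap\VV^{n+1}$ \cite[Theorem 4.5]{ALS}.

\smallskip\noindent{\bf (P2)} Every domain $W$ of $g_n$ satisfies $\mod(V^n\sm W)\ge m_{n-1}/d$ \cite[Lemma 2.2]{AKLS}. Moreover, for some positive increasing function $\rho$,
$$
m_{n+1}\ge \frac{m_n}{d}+\frac{s_n\,m_{n-1}}{d^2},\qquad M_{n+1}\ge\tM_n\ge\rho(M_n)\,m_n
$$
\cite[Lemma 4.2]{ALS}.

\smallskip\noindent{\bf (P3)} If $c'\in Z\cap\tVV^{n+2}(c)$, then $s_i(c')=s_i(c)$ for $i<n$, and $s_n(c')\ge s_n(c)$. Equality holds exactly when $c'\in\VV^{n+2}(c)$ \cite[proof of Lemma 5.3]{ALS}.

\smallskip\noindent{\bf (P4)} Let $Y\subset V^1$ be a critical piece. The set of points whose orbits avoid $\inter Y$ moves holomorphically over $\inter\YY$. The motion commutes with the dynamics and preserves B\"ottcher coordinates \cite[Lemma 3.5]{ALS}.

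\smallskip\noindent{\bf (P5)} Let $Q$ be a child of $V\subset V^1$, with $f^t(Q)=V$, and let $\partial V\subset A\subset V$. Let $h_c$ be a holomorphic motion of $A$ over a neighborhood of $\QQ$ that extends the natural motion of $\partial V$. Then for each $z\in A$ the equation $h_c(z)=\xi_t(c)$ has a unique solution $c=\chi(z)\in\QQ$. The map $\chi$ is continuous and injective. If the $h_c$, $c\in\QQ$, are $K$-qc on $\inter A$, then $\chi$ is qc there, with dilatation bounded in terms of $K$ \cite[Lemma 2.1 and Corollary 3.7]{ALS}.

\smallskip
The same statements hold in each of the countably many Multibrot copies, with $f$ replaced by its renormalization and with constants depending on the copy \cite[\S6.1.1 and Remark 6.1]{ALS}. So the recurrent Yoccoz parameters form a countable union of sets $Z$ satisfying (P1)--(P5).

We also use the $\lambda$-lemma. A holomorphic motion over a disk extends to the whole plane, and $\log\operatorname{Dil}(h_c)$ is at most the hyperbolic distance from $c$ to the base point.

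\section{Reaching the large scale}

\subsection{Diffuse measures}\label{diffuse}
A Radon measure $\nu$ on $\C$ is {\it diffuse} if there is a function $\omega:(0,\infty)\to(0,1)$, decaying exponentially at infinity, such that
\begin{equation}\label{dif}
\nu(A)\le\omega(m)\,\nu(\inter B)
\end{equation}
for all closed Jordan disks $A\subset\inter B$ with $\mod(B\sm A)\ge m$.

\begin{lemma}\label{graph}
The length $\nu$ on the graph $\Gamma$ of a $1$-Lipschitz function $\R\to\R$ is diffuse.
\end{lemma}

\begin{proof}
By Teichm\"uller's modulus estimate, $\dist(A,\partial B)\ge\kappa(m)\diam A$, where $\kappa(m)>0$ grows exponentially with $m$. We have $\nu(A)\le\sqrt2\diam A$. If $\Gamma$ meets $A$, then it crosses the annulus, so $\nu(\inter B\sm A)\ge\kappa(m)\diam A$. Take $\omega=\sqrt2/(\sqrt2+\kappa)$.
\end{proof}

For the rest of this section $\nu$ is a diffuse measure, and $Z$ is as in \S\ref{nest}.

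\begin{lemma}\label{density}
Let $X\subset Z$ be a Borel set and let $\eps>0$. Suppose that every $c\in X$ lies in arbitrarily deep parapuzzle pieces $\YY$ with $\nu(X\cap\YY)\le(1-\eps)\nu(\inter\YY)$. Then $\nu(X)=0$.
\end{lemma}

\begin{proof}
Let $O\supset X$ be open. Such pieces contained in $O$ cover $X$, and the maximal ones have disjoint interiors. Hence $\nu(X)\le(1-\eps)\nu(O)$. Now let $\nu(O)\to\nu(X)$.
\end{proof}

\subsection{Growth of the moduli}
Let $\SSS$ be the set of $c\in Z$ such that, for all large $n$,
\begin{equation}\label{S}
s_n\ge1,\qquad m_n\ge n,\qquad \tM_n\ge1 .
\end{equation}

\begin{lemma}\label{growth}
$\nu(Z\sm\SSS)=0$.
\end{lemma}

\begin{proof}
Put $a_0=\rho(\delta)\delta$, $a_1=\min\{1,\rho(a_0)\delta/d\}$, and $a_k=2^k$ for $k\ge2$. Fix an integer $K$ so large that
$$
\rho(a_1)\,(K/d^2)^{[k/2]}\,\delta/d\ \ge\ 2^k\qquad\text{for all }k\ge2 .
$$
Take a parameter in $Z$ and a level $n$ given by (P1). Let $c\in Z\cap\VV^{n+1}$ satisfy $s_{n+i}\ge K$ for $0\le i<k$. By (P2) and induction,
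\begin{equation}\label{ind}
m_{n+i}\ge(K/d^2)^{[i/2]}\,\delta/d,\qquad M_{n+i+1}\ge\tM_{n+i}\ge a_i,\qquad 0\le i\le k .
\end{equation}
In particular, $c\in\SSS$ if $s_{n+i}\ge K$ for all $i\ge0$. So $(Z\sm\SSS)\cap\VV^{n+1}$ is covered by the sets
$$
X_{k,j}=\{c\in Z\cap\VV^{n+1}:\ s_{n+i}\ge K\text{ for }0\le i<k,\ \ s_{n+k}=j\},
$$
where $k\ge0$ and $0\le j<K$.

Remove these sets from $\inter\VV^{n+1}$ one by one, in lexicographic order. Let $c\in X_{k,j}$. By (P3), the piece $\tVV^{n+k+2}(c)$ misses all the sets removed before $X_{k,j}$, and it meets $X_{k,j}$ only within $\VV^{n+k+2}(c)$. Apply (\ref{dif}) and (\ref{ind}) to the maximal pieces of this kind. We find that $X_{k,j}$ takes away at most the fraction $\omega(a_k)$ of the measure that was left. The fraction that survives all removals is therefore at least
$$
\prod_{k\ge0}(1-\omega(a_k))^K>0 .
$$
Lemma \ref{density} finishes the proof.
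\end{proof}

\subsection{Climbing the principal nest}

\begin{lemma}\label{climb}
For $\nu$-almost every $c\in Z$ there is a level $l\ge1$ with $m_l>0$ such that $V^l$ has infinitely many children.
\end{lemma}

\begin{proof}
Fix $c_0\in\SSS$, and consider levels $j$ so large that (\ref{S}) holds from $j-1$ on.

\smallskip
{\it One step up.} Let $G:V^{j+1}\to V^j$ be the central branch of $g_j$. Let $W_*$ be the domain of $g_j$ containing $G(0)$. It is non-central because $s_j\ge1$. Put
$$
E_j=G^{-1}(V^{j+1}\cup W_*)\subset V^{j+1}.
$$
This set consists of $d+1$ puzzle pieces. Since $G$ has degree $d$, (P2) shows that each of these pieces $X$ satisfies
\begin{equation}\label{Emod}
\mod(V^{j+1}\sm X)\ge m_{j-1}/d^2\ge (j-1)/d^2 .
\end{equation}

The same objects are defined for every $c\in Z\cap\VV^{j+2}$. For such $c$, let $Q$ be a child of $V^{j+1}$ with $f^t(Q)=V^{j+1}$, and suppose that $y=\xi_t(c)\notin E_j(c)$. Then $G(y)$ lies in a non-central domain of $g_j$ which does not contain $G(0)$. So $g_j\circ G$ maps a piece around $y$, contained in $V^{j+1}$, univalently onto $V^j$. The pullback of this piece by $f^t|Q$ is a child $Q'\subset Q$ of $V^j$. If instead $y\in E_j(c)$, we say that the step {\it fails}.

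\smallskip
{\it Failure is unlikely.} The orbits of $\partial V^{j+1}$ and of $\partial E_j$ avoid $\inter\tV^{j+2}$. Indeed, they do not enter $\inter V^{j+1}$ at positive times. At time zero, we use that $G(\inter\tV^{j+2})\subset\inter W_*$, while $G(\partial E_j)$ misses $\inter W_*$. By (P4), these boundaries move holomorphically over $\inter\tVV^{j+2}$.

Extend this motion, based at $c_0$, to the plane. As $\tM_j\ge1$, its dilatation over $\VV^{j+2}$ is bounded by an absolute constant. The parapuzzle piece $\QQ$ of any child $Q$ as above lies in $\VV^{j+2}$. So (P5) gives a $K_0$-qc embedding $\chi:V^{j+1}\to\QQ$, with $K_0$ absolute. The parameters in $\QQ$ for which the step fails belong to $\chi(E_j)$. By (\ref{dif}) and (\ref{Emod}), their measure is at most
\begin{equation}\label{fail}
\eps_j\,\nu(\inter\QQ),\qquad\text{where }\ \eps_j=(d+1)\,\omega\Big(\frac{j-1}{K_0d^2}\Big).
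\end{equation}

\smallskip
{\it Many steps.} Let $l=l(c_0)\ge2$ be minimal such that (\ref{S}) holds from $l-1$ on and $\sum_{j\ge l}\eps_j\le1/2$. Let $n\ge l$. For $c\in Z\cap\VV^{n+2}(c_0)$, start with the child $V^{n+2}$ of $V^{n+1}$, and make the steps $j=n,n-1,\dots,l$ until one of them fails.

The steps that lead to a child $Q$ are determined by the combinatorics up to the depth of $Q$. So, for a given $j$, the parapuzzle pieces from which step $j$ is made either coincide or have disjoint interiors. Summing (\ref{fail}), we see that the parameters for which some step fails have measure at most $\frac12\nu(\inter\VV^{n+2})$. For all the others, $V^l$ has a child contained in $V^{n+2}$.

Let $B_{l,D}$ be the set of $c\in\SSS$ with $l(c)=l$ for which all children of $V^l$ have depth at most $D$. We have shown that if $c_0\in B_{l,D}$, then
$$
\nu(B_{l,D}\cap\VV^{n+2})\le\tfrac12\,\nu(\inter\VV^{n+2})
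$$
for all large $n$. So $\nu(B_{l,D})=0$ by Lemma \ref{density}. Together with Lemma \ref{growth}, this proves the claim.
\end{proof}

\subsection{Conical parameters (Theorem \ref{conical})}
The theorem follows from Lemma \ref{climb} and the next two lemmas.

\begin{lemma}
Let $c_0\in Z$. If $m_l>0$ and $V^l$ has infinitely many children for some $l\ge1$, then $c_0$ is conical.
\end{lemma}

\begin{proof}
Let $f^t:Q\to V^l$ be a child. Iterate $g_l$ until $\xi_t(c_0)$ first lands in $V^{l+1}$. Only non-central branches are used, and their composition maps a piece inside $V^l$ univalently onto $V^l$. Pulling back, we get a child inside $Q$ whose critical value lies in $V^{l+1}$. So there are children $f^{t_k}:Q_k\to V^l$, of depths tending to infinity, with $y_k=\xi_{t_k}(c_0)\in V^{l+1}$.

Choose an open Jordan disk $U$ with $V^{l+1}\subset U\Subset\inter V^l$. The pieces $\QQ_k$ shrink to $c_0$. So for large $k$ the motion of $\partial V^l$ over a neighborhood of $\QQ_k$ can be extended by the identity on $U$. Then (P5) gives a continuous injection $\chi_k:U\to\QQ_k$ with $\xi_{t_k}\circ\chi_k=\mathrm{id}$ and $\chi_k(y_k)=c_0$. As an inverse branch of a polynomial, it is univalent.

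Put $r_k=\eta|\chi_k'(y_k)|$, where $\eta=\frac14\dist(V^{l+1},\partial U)$. By Koebe's theorem, $\D_{r_k}(c_0)\subset\chi_k(U)$, so $r_k\to0$. The functions $\xi_{t_k}(c_0+r_k\zeta)$ map $\D$ into $U$, and their derivatives at $0$ have modulus $\eta$. A subsequence converges to a non-constant function.
\end{proof}

The non-recurrent case is well known (compare \cite{T,RL}). We include the short proof.

\begin{lemma}
A Yoccoz parameter $c_0$ with non-recurrent critical point is conical.
\end{lemma}

\begin{proof}
Let $x_n=\xi_n(c_0)$. By Ma\~n\'e's theorem \cite{Ma}, the closure of $\{x_n\}_{n\ge1}$ is an expanding set. So near $c_0$ it has a holomorphic motion $h_c$ commuting with the dynamics. Put $u_n(c)=\xi_n(c)-h_c(x_n)$. Since $c_0\in\partial\MM$ \cite{RL}, the function $u_1$ is not identically zero. Write $u_1(c)\sim a(c-c_0)^k$.

Let $D_n=|Df_{c_0}^{n-1}(x_1)|$. For a small $\eta>0$, define $r_n$ by $|a|r_n^kD_n=\eta$. The $x_i$ stay away from $0$, so
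$$
u_{i+1}=u_i\,Df_{c_0}(x_i)\,\big(1+O(|u_i|+|c-c_0|)\big).
$$
Also $\sum_{i\le n}D_i=O(D_n)$ and $nr_n\to0$. For large $n$, induction on $i\le n$ therefore gives
$$
\tfrac12D_i|u_1|\le|u_i|\le2D_i|u_1|\quad\text{on }\D_{r_n}(c_0).
$$
Thus $\xi_n(c_0+r_n\zeta)-x_n$ differs by $O(r_n)$ from a function of modulus comparable to $\eta|\zeta|^k$. A subsequence has a non-constant limit.
\end{proof}

\section{Analytic arcs in Julia sets}

\subsection{Real multipliers}
We use the following case of the dynamical Andr\'e--Oort conjecture.

\begin{thm}[\cite{GKNY}]\label{DAO}
An irreducible algebraic curve in $\C^2$ that contains infinitely many points $(x,y)$ with $x$ and $y$ both pcf is a horizontal line, a vertical line, or a line $y=\zeta x$ with $\zeta^{d-1}=1$.
\end{thm}

For $N\ge1$, consider the polynomial
$$
R_N(c,\lambda)=\prod_{f_c^N(p)=p}\big(\lambda-Df_c^N(p)\big)\ \in\ \mathbb Z[c,\lambda].
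$$
As $c\to\infty$, we have $|z|\sim|c|^{1/d}$ on $J(f_c)$. So all the roots $\lambda$ tend to $\infty$.

\begin{lemma}\label{finite}
For each $N$, there are only finitely many pcf parameters $c\notin\Sigma$ such that $f_c^N$ has a fixed point with real multiplier.
\end{lemma}

\begin{proof}
Let $P(x,y)$ be the resultant of $R_N(x,\cdot)$ and $R_N(y,\cdot)$. It is not identically zero, as one sees by fixing $x$ and letting $y\to\infty$. A real multiplier of $f_c^N$ is also a multiplier of $f_{\bar c}^N$, so $P(c,\bar c)=0$. If $c$ is pcf, then so is $\bar c$.

By Theorem \ref{DAO}, all but finitely many such pairs $(c,\bar c)$ lie on finitely many lines of the three listed kinds. A horizontal or vertical line contains only one point of the form $(c,\bar c)$. And $\bar c=\zeta c$ implies $c^{d-1}\in\R$.
\end{proof}

\subsection{Invariant intervals}
Let $p$ be a repelling fixed point of $g=f^N$, with multiplier $\Lambda$. Its {\it Poincar\'e function} is the entire function $\Phi$ determined by
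$$
\Phi(\Lambda z)=g(\Phi(z)),\qquad\Phi(0)=p,\qquad\Phi'(0)=1 .
$$
Since $\Phi(z)=g^n(\Phi(\Lambda^{-n}z))$, its local degrees are powers of $d$, and its critical values are among the points $\xi_j(c)$, $j\ge1$.

\begin{lemma}\label{straight}
Let $c\in\NN$, and let $\gamma\subset J$ be an analytic arc containing an iterated preimage of a periodic point $p$. Let $g=f^N$ fix $p$ and every germ of an arc of $J$ at $p$. Then $\Lambda>1$, and $\Phi(u\R_+)\subset J$ for some $u$ with $|u|=1$.
\end{lemma}

\begin{proof}
Some iterate of $f$ maps a subarc of $\gamma$ onto an arc of $J$ that starts at $p$ and has a tangent direction $u$ there. Its local preimage $A$ under $\Phi$ starts at $0$ in the direction $u$. The germ of $A$ is invariant under multiplication by $\Lambda$, so $\Lambda$ is positive. After shortening $A$, we have $\Lambda^{-1}A\subset A$. For any $z\in A\sm\{0\}$, the points $\Lambda^{-n}z$ tend to $0$ along $A$. Hence $z\in u\R_+$. So $A$ is a segment, and the claim follows from the invariance of $J$.
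\end{proof}

\begin{lemma}\label{interval}
In the situation of Lemma \ref{straight}, assume that $c$ is not pcf. Then $d$ is even, and there are integers $T,j\ge1$ such that
\begin{equation}\label{inv}
L=\Phi(u[0,T])\quad\text{satisfies}\quad g(L)\subset L\quad\text{and}\quad\xi_j(c)\in L .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(t)=\Phi(ut)$ for $t\ge0$, and let $L=\phi([0,\infty))$. Then $g(L)=L$.

\smallskip
{\it The closure of $L$ is an arc.} Since $\overline L$ is a subcontinuum of a dendrite, it suffices to check that $L$ meets at most two branches at any point $b\in J$. This is clear if $b\notin L$. If $b$ is a critical value of $\Phi$, then it is postcritical. As $c$ is not pcf, $b$ is then neither preperiodic nor precritical, and (T2) applies.

Otherwise, at each visit to $b$ at a positive time, the path $\phi$ crosses $b$ along an analytic arc. Between two consecutive visits it stays in one branch. So the two arcs share a one-sided germ at $b$, and by analyticity they coincide near $b$. Hence all visits use the same two branches.

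\smallskip
{\it $L$ is closed.} The set $F=\overline L\sm L$ consists of at most two endpoints. Since $g(\overline L)=\overline L$ and $g(L)=L$, the map $g$ permutes $F$, and $F$ has no other preimages in $\overline L$. The points of $F$ are repelling periodic points. So $F$ has arbitrarily small neighborhoods $U$ with $g^{-1}(U)\cap\overline L\subset U$. Choose $U$ disjoint from $\phi([0,1])$. Then $L=\bigcup_n g^n(\phi([0,1]))$ misses $U$, which forces $F=\emptyset$. It follows that $L=\phi([0,T])$ for large $T$.

\smallskip
{\it $L$ meets the critical orbit.} The path $\phi$ takes values in an arc and is not injective. So it turns back at some time $t_0>0$. At $ut_0$ the function $\Phi$ has even local degree. Hence $d$ is even, and $\phi(t_0)=\xi_j(c)$ for some $j\ge1$.
\end{proof}

\subsection{Rigidity (Theorem \ref{arcs})}
Consider data of the following kind: integers $N,T,j\ge1$; a closed disk $B$ with rational center and radius; and a repelling fixed point $p(c)$ of $f_c^N$ that depends holomorphically on $c$ in a neighborhood of $B$. There are countably many such data. For each, let $\mathcal X$ be the set of $c\in B$ such that the multiplier of $p(c)$ is real and (\ref{inv}) holds for some $u$ with $|u|=1$.

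By (\ref{inv}), the critical orbit is bounded for $c\in\mathcal X$. Thus
$$
\mathcal X\subset\MM .
$$
The Poincar\'e function is holomorphic in $(c,z)$. So $\mathcal X$ is defined from real-analytic equations by quantifiers ranging over compact intervals and the unit circle. By Gabrielov's theorem, $\mathcal X$ is a bounded subanalytic set. In particular, it has finitely many isolated points, and each of its other points is the endpoint of an arc in $\mathcal X$ (see \cite{BM}).

Now let $c\in\NN$ be a non-pcf parameter whose Julia set contains an analytic arc. By (T1), (T2) and Lemmas \ref{straight} and \ref{interval}, the degree $d$ is even and $c$ belongs to one of the sets $\mathcal X$.

Suppose that $c\notin\Sigma$ and that $c$ is not isolated in $\mathcal X$. Then $c$ is the endpoint of an arc in $\mathcal X\sm\Sigma$. This arc lies in $\MM$, so by (T3) it contains infinitely many pcf parameters. At each of them $f^N$ has a fixed point with real multiplier. This contradicts Lemma \ref{finite}.

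So the only possible exceptions to the theorem are the pcf parameters and the isolated points of the sets $\mathcal X$. These form a countable set.\qed

\section{Conclusion}

\subsection{Curves (Theorem \ref{main})}
Up to a set of zero length, a rectifiable curve is covered by countably many rotated graphs of $1$-Lipschitz functions. So we may assume that $\Gamma$ is such a graph. By Lemma \ref{graph} and Theorem \ref{conical}, almost every $c\in\Gamma\cap\NN$ is conical. Moreover, almost every such $c$ is a density point of $\Gamma\cap\MM$ in $\Gamma$ at which $\Gamma$ has a unit tangent $\tau$.

Fix such a $c$, and let $\Psi(\zeta)=\lim\xi_{n_k}(c+r_k\zeta)$ be non-constant. For each $x\in(-1,1)$ there are $c_k\in\Gamma\cap\MM$ with $(c_k-c)/r_k\to\tau x$. Then $\xi_{n_k}(c_k)\to\Psi(\tau x)$. The orbits of the points $\xi_{n_k}(c_k)$ under $f_{c_k}$ are uniformly bounded. Hence $\Psi(\tau x)$ has a bounded orbit under $f_c$, and by (T1)
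$$
\Psi\big(\tau\cdot(-1,1)\big)\subset J(f_c).
$$
So $J(f_c)$ contains an analytic arc, and Theorem \ref{arcs} gives the first assertion.

For even $d$, almost every real parameter in $\MM$ is hyperbolic, Collet--Eckmann or infinitely renormalizable \cite[Theorem 1.1]{ALS}. This gives the second assertion.\qed

\begin{proof}[Proof of Corollary \ref{lines}]
We only need to check that a line contains countably many neutral parameters. On the line, $\bar c=\sigma(c)$ for some complex affine map $\sigma$. If $f_c^N$ has a multiplier $\lambda$ with $|\lambda|=1$, then $R_N(c,\lambda)=R_N(\sigma(c),1/\lambda)=0$. The existence of a common root of these two equations is an algebraic condition on $c$, and it fails for large $c$. So it holds for only finitely many $c$.
\end{proof}

\subsection{Continua (Theorem \ref{veins})}
By (T3), the continuum $X$ contains infinitely many non-renormalizable $\alpha$-Misiurewicz parameters, all in one limb and outside $\Sigma$. By Lemma \ref{finite}, one of them, $c_1$, satisfies
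\begin{equation}\label{nonreal}
Df^q(\alpha)\notin\R,\qquad\text{where }f=f_{c_1}.
\end{equation}

Let $\theta$ be the local inverse of $f$ fixing $\alpha$. Take a short arc $A\subset J$ starting at $\alpha$, so that $\theta^q(A)\subset A$. The arcs $A_i=\theta^i(A)$, $0\le i<q$, represent the $q$ branches at $\alpha$. Choose a round disk $D$ centered on $A$ such that $2D$ misses the finite postcritical set. Fix a closed arc $I\subset A\cap D$. All inverse branches of iterates of $f$ are univalent on $2D$.

\begin{lemma}\label{copies}
There is $\kappa>0$ such that for every $x\in I$ and all small $\eps>0$, some inverse branch $\phi:D\to\D_\eps(x)$ satisfies $\phi(I)\subset I$ and $|\phi'|\ge\kappa\eps$ on $D$.
\end{lemma}

\begin{proof}
First, every arc $\gamma\subset J$ contains $\psi(I)$ for some inverse branch $\psi$. Indeed, by (T1), some iterate maps a subarc of $\gamma$ homeomorphically onto an arc starting at $\alpha$, and the latter contains some $\theta^k(I)$. By Koebe's theorem, $\psi(D)$ is small if $\gamma$ is small.

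It is enough to find $\kappa$ along a subsequence of any given sequences $x_k\in I$, $\eps_k\to0$. The map $f$ is subhyperbolic, so small disks centered on $J$ can be iterated to a definite size with bounded degree \cite{CJY}. Thus, along a subsequence and for suitable $n_k$, the maps
$$
F_k(\zeta)=f^{n_k}(x_k+\eps_k\zeta)
$$
converge on $\D$ to a non-constant map $F$.

The rescaled arcs $I_k=(I-x_k)/\eps_k$ cross a fixed circle around $0$ on which $F'\ne0$. Pass to a further subsequence. We obtain a disk $B$ with $2B\subset\D$ such that $F_k$ is univalent on $2B$, and subarcs $\gamma_k\subset I_k\cap B$ of definite diameter. The images $F_k(\gamma_k)$ are arcs in the dendrite $J$. We may assume that their endpoints converge to two distinct points. Then, for large $k$, they contain a common arc $\gamma$.

Choose $\psi$ with $\psi(I)\subset\gamma$ and with $\psi(D)$ so small that it lies in a compact subset of $F(2B)$. The branches $\phi_k=x_k+\eps_k\,(F_k|2B)^{-1}\circ\psi$ are as required.
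\end{proof}

\begin{lemma}\label{cantor}
The arc $I$ contains the limit set $L$ of a finite system of contracting inverse branches, with $\dim_H L>1$.
\end{lemma}

\begin{proof}
Suppose that $I$ has finite length. Then it has a tangent line at some point $x$. Let $\phi_\eps$ be the branches given by Lemma \ref{copies} at $x$. A limit of the maps $(\phi_\eps-x)/\eps$ is univalent on $D$ and sends $I$ into a line. So $I$ is analytic. By (T1) it contains a preimage of $\alpha$, and Lemma \ref{straight} contradicts (\ref{nonreal}).

Thus $I$ has infinite length. Let $n(\eps)$ be the largest number of disjoint closed disks of radius $\eps$ centered on $I$. Then $\eps\, n(\eps)\to\infty$ as $\eps\to0$. Fix a small $\eps$ with $\kappa\eps\, n(\eps)>1$, and take one branch from Lemma \ref{copies} for each of these disks. The limit set $L$ lies in $I$, and
$$
\dim_HL\ge\frac{\log n(\eps)}{\log(1/\kappa\eps)}>1 .
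$$
\end{proof}

It remains to carry $L$ to the parameter plane. Let $L_k=\theta^k(L)$, and let $P$ be the union of $\alpha$ and the forward orbits of all the $L_k$. This set is compact and forward invariant. It does not contain $0$, because the critical orbit lands at $\alpha$, while the orbits of points of $L$ keep returning to $L$. Let $\mathcal R$ be the union of the external rays landing on $P$.

The set $P\cup\mathcal R$ is closed, forward invariant, and stays away from $0$. So $f$ is uniformly expanding on it. For $c$ near $c_1$, each orbit in it is therefore shadowed, at a uniformly small distance, by a unique orbit of $f_c$. This defines a holomorphic motion $h_c$ of $P\cup\mathcal R$, which we extend to the plane. All points of $h_c(\mathcal R)$ escape to infinity under $f_c$.

Choose $n$ with $\xi_n(c_1)=\alpha$, and put
$$
\pi(c)=h_c^{-1}(\xi_n(c)).
$$
This map has three properties near $c_1$.
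\begin{itemize}
\item If $c\in\MM$, then $\pi(c)\notin\mathcal R$.
\item $\pi(c)=\alpha$ only for $c=c_1$, since this equation makes $c$ pcf with bounded period and preperiod.
\item For every $\beta<1$, the map $\pi$ is $\beta$-H\"older in a neighborhood of $c_1$.
\end{itemize}
For the last property, note that $h_c(\pi(c))-h_c(\pi(c'))=O(|c-c'|)$, and that the dilatation of $h_c^{-1}$ tends to $1$ as $c\to c_1$.

Let $X'\ni c_1$ be a small subcontinuum of $X$ with more than one point. Then $\pi(X')$ is a continuum that avoids $\mathcal R$ and contains $\alpha$ and some other point $y$. The rays landing at $\alpha$ cut the plane into $q$ open sectors. The sector containing $y$ also contains $A_i\sm\{\alpha\}$ for some $i$. Join $y$ to the far endpoint $b$ of $A_i$ by a path within this sector.

Take $k\equiv i \pmod q$ large and $x\in L_k$. Then $x$ lies on $A_i$ close to $\alpha$. By (T2), the rays landing at $x$, together with $x$ itself, separate $\alpha$ from $b$. As $J$ is locally connected, these rays are close to the rays landing at $\alpha$, uniformly on bounded sets. So they miss our path, and they separate $\alpha$ from $y$. The continuum $\pi(X')$ avoids the rays, so it must pass through $x$.

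Thus $\pi(X')\supset L_k$. Choosing $\beta$ close to $1$, and $X'$ accordingly small, we conclude that
$$
\dim_H X\ \ge\ \beta\dim_H L_k\ =\ \beta\dim_H L\ >\ 1 .
$$
This proves Theorem \ref{veins}.\qed

\end{document}
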